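\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, mathtools, enumitem}
\usepackage[mathscr]{euscript}
\usepackage[hidelinks]{hyperref}

\newcommand\cH{\mathscr{H}}
\newcommand\cL{\mathscr{L}}
\newcommand\cN{\mathscr{N}}
\newcommand\cP{\mathscr{P}}
\newcommand\cS{\mathscr{S}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fb{\mathfrak{b}}
\newcommand\fg{\mathfrak{g}}
\newcommand\fh{\mathfrak{h}}
\newcommand\fk{\mathfrak{k}}
\newcommand\fm{\mathfrak{m}}
\newcommand\bA{\mathbf{A}}
\newcommand\bC{\mathbf{C}}
\newcommand\bE{\mathbf{E}}
\newcommand\bL{\mathbf{L}}
\newcommand\bR{\mathbf{R}}
\newcommand\bZ{\mathbf{Z}}
\newcommand\sfM{\mathsf{M}}
\newcommand\ph{\varphi}
\newcommand\oV{\overline{V}}
\newcommand\oL{\overline{\Lambda}}
\newcommand\rest{\mathrm{rest}}
\newcommand\module{\text{-}\mathrm{mod}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\LS}{LS}
\DeclareMathOperator{\Ind}{Ind}
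\DeclareMathOperator{\IndCoh}{IndCoh}
\DeclareMathOperator{\TwoIndCoh}{2IndCoh}
\DeclareMathOperator{\Nilp}{Nilp}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Vect}{Vect}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator*{\colim}{colim}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Wild local geometric Langlands for $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a local geometric Langlands equivalence with restricted variation for $\GL_n$, with no condition on the ramification. For every irregular type we construct a Hecke category and identify it with the affine Hecke category of a twisted Levi subgroup. After extension of scalars, these Hecke categories detect every categorical representation of the loop group. The equivalence then follows from the tame theorem of Dhillon and Taylor.
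\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
We classify the categorical representations of the loop group of $\GL_n$ with restricted variation in terms of connections on the punctured disc, allowing arbitrary irregular singularities. The regular singular part of this classification is a theorem of Dhillon--Taylor \cite{DT25}, extending Bezrukavnikov's equivalence \cite{Bez16}. We show that all the other parts reduce to it.

\subsection*{Background}
The local geometric Langlands conjecture \cite{FG06} concerns categories with an action of a loop group. It predicts that they are equivalent to ind-coherent sheaves of categories, with nilpotent singular support, on the stack of connections on the punctured disc for the dual group. In its restricted form (see \cite{Gai25}), this stack is replaced by the disjoint union of the formal neighborhoods of the loci where the semisimplification is constant.

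The affine Hecke category sees only representations of depth zero, which correspond to regular singular connections. These are the subject of \cite{Bez16, DT25, DLYZ25}, and recent work on the ramified theory, such as \cite{Fae24, Nam26}, also takes place at Iwahori level. To go further one must attach an irregular type to a representation of positive depth. One must then describe all the representations with a given irregular type, together with the functors between them. We do both for $\GL_n$.

\subsection*{Notation}
Let $k$ be an algebraically closed field of characteristic zero and let $F \coloneqq k((t))$. Write $G$ for the loop group $\GL_n(F)$, and $G\module$ for the 2-category of DG categories with a strong $G$-action.

An \emph{irregular type} $\ph$ is a finite collection of triples $(E_i, \ph_i, m_i)$. Here $E_i = k((u_i))$ with $u_i^{e_i} = t$, the element $\ph_i \in u_i^{-1}k[u_i^{-1}]$ generates $E_i$ over $F$, and $m_i \geq 1$. We require that $\sum e_im_i = n$ and that the $\ph_i$ be pairwise non-conjugate. Each $\ph_i$ is considered up to Galois conjugacy. The regular singular case is $\ph = 0$.

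Identifying $F^n$ with $\bigoplus E_i^{m_i}$ gives a twisted Levi subgroup
\[M \coloneqq \textstyle\prod \GL_{m_i}(E_i) \subset G.\]
Let $m \coloneqq \sum m_i$ and let $T \coloneqq (k^\times)^m \subset M$ be the constant diagonal torus. For $1 \leq a \leq m$, write $E_a, u_a, e_a, \ph_a$ for the data of the factor containing the $a$-th coordinate. Let $I \supset T$ be an Iwahori subgroup of $M$, with prounipotent radical $I^0$.

In Section \ref{SecTypes} we construct a compact open prounipotent subgroup $K \subset G$, normalized by $T$, and a character of $K$ that we also call $\ph$. Set
\[\cP_\ph \coloneqq D(G/K, \ph), \qquad \cH_\ph \coloneqq D(K, \ph \backslash G/K, \ph), \qquad \cH_M \coloneqq D(I^0 \backslash M/I^0).\]
These are categories of all D-modules; no monodromicity is imposed.

By the Levelt--Turrittin theorem, every semisimple connection of rank $n$ over $F$ has the form
\begin{equation}\label{Parameter}
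\tau(\ph, s) \coloneqq \bigoplus_{a = 1}^m \Ind_{E_a}^F\Big(d + \ph_a \frac{dt}{t} + \Big(s_a - \frac{e_a - 1}{2}\Big)\frac{du_a}{u_a}\Big), \qquad s \in k^m.
\end{equation}
The vector $s$ also defines a Kummer character sheaf on $T$.

\begin{definition}
Let $C \in G\module$ and let $k' \supset k$ be algebraically closed. A semisimple connection over $k'((t))$ \emph{occurs} in $C$ if it is isomorphic to some $\tau(\ph, s)$ with $((C \otimes k')^{K, \ph})^{T, s} \not\simeq 0$. We say that $C$ has \emph{restricted variation} if every connection occurring in it, for every $k'$, is defined over $k$. These $C$ form a full 2-subcategory $G\module^{\rest}$.
\end{definition}

\subsection*{Statement of results}
Let $\LS_n^{\rest}$ be the stack of rank $n$ connections over $F$ with restricted variation. Its connected components are indexed by the semisimple connections. This stack and the 2-category on the right below are recalled in Section \ref{SecProof}.

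\begin{theorem}\label{Main}
For $k = \bC$, there is an equivalence of 2-categories
\[G\module^{\rest} \simeq \TwoIndCoh_{\Nilp}(\LS_n^{\rest}).\]
A semisimple connection occurs in $C$ if and only if the image of $C$ is nonzero on the corresponding component.
\end{theorem}

On the regular singular components this is the equivalence of \cite{DT25}. It matches depth with slope and central characters with determinants (Proposition \ref{Depth}).

We deduce Theorem \ref{Main} from the following result, which holds over any $k$ and applies to all representations, restricted or not.

\begin{theorem}\label{Structure}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item\label{Structure1} For each irregular type there is a monoidal equivalence $\cH_M \simeq \cH_\ph$.
\item\label{Structure2} The functor
\[\textstyle\prod_\ph \cH_\ph\module \rightarrow G\module, \qquad (\cN_\ph) \mapsto \bigoplus_\ph \cP_\ph \otimes_{\cH_\ph} \cN_\ph\]
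is fully faithful. For every $C \in G\module$, the counit
\[\textstyle\bigoplus_\ph \cP_\ph \otimes_{\cH_\ph} C^{K, \ph} \rightarrow C\]
is fully faithful and has a continuous right adjoint.
\item\label{Structure3} If $C \in G\module$ is nonzero, then some semisimple connection occurs in it, over some extension of $k$.
\end{enumerate}
\end{theorem}

\subsection*{Construction of the functor}
The main difficulty is to construct any monoidal functor $\cH_M \rightarrow \cH_\ph$. For $p$-adic groups one compares presentations of the two algebras. For categories one must also provide the higher coherences.

Suppose first that $M$ has a single factor. Each point $x$ in the closed alcove of $M$ gives a subgroup of $G$ with a Heisenberg quotient. Its categorical Weil representation gives an action of the finite Hecke category at $x$ on $\cP_\ph$. This Weil representation is unique up to a noncanonical equivalence, so the possible choices form a fibration with connected fibers. The base is the alcove modulo rotation, which has the homotopy type of a circle. Therefore a coherent choice exists. The finite actions then assemble into an action of $\cH_M$ by a colimit argument. The general case follows by applying a Jacquet functor.

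To see that the functor is an equivalence, we compare the two sides on each Bruhat stratum. Rigidity then reduces fully faithfulness to a statement about maps out of the unit.

\subsection*{Comparison to other work}
Our strategy comes from the theory of types for $p$-adic groups. The subgroups below are the analogs of those of Yu \cite{Yu01}. Theorem \ref{Structure}\ref{Structure1} categorifies the Hecke algebra isomorphisms of Howe--Moy \cite{HM90} and Bushnell--Kutzko \cite{BK93}; see \cite{AFMO24} for other groups. The proof of \ref{Structure3} follows the descent method of Moy--Prasad \cite{MP94} and Fintzen \cite{Fin21}. Types were combined with a tame equivalence to treat $p$-adic $\GL_n$ in \cite{BZCHN24}.

For categorical representations, Yang \cite{Yan21} constructed the depth filtration and proved generation by unrefined minimal types. Kamgarpour--Schedler \cite{KS15} geometrized principal series types. Lemma \ref{Colimit} is a variant of a theorem of Tao--Travkin \cite{TT20}; see also the appendix on this theorem in \cite{LNY24}. We recall that Dhillon, Varshavsky and Yang have announced an approach to the restricted conjecture through Moy--Prasad theory. We know of no written account and do not use it.

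\subsection*{Related questions}
Three things are not proved here. We do not treat other groups, for which $M$ need not be a product of restrictions of scalars of split groups. We do not describe how different irregular types are glued together in an unrestricted family. Finally, our equivalence depends on $t$ and on the choice of Weil representations, and we do not characterize it through Whittaker models or the global correspondence.

\section{Preliminaries}
This section fixes our conventions. It also records two elementary lemmas, one about Heisenberg groups and one about conjugation. All constructions commute with extension of $k$.

\subsection*{Categorical representations}
Categories are presentable DG categories, and functors are continuous. An $H$-category is a module over $D(H)$ with its $*$-convolution; see \cite{Ber17, Gai20}. We omit the convolution sign and write $X \sim Y$ for an isomorphism up to cohomological shift. The functor $\Ind_H^Q \coloneqq D(Q) \otimes_{D(H)} -$ is left adjoint to restriction.

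Let $\fg \coloneqq \mathfrak{gl}_n(F)$, and let $\langle a, b \rangle$ be the constant term of $\tr(ab)$. Suppose that $K = \exp \fk$ is compact open and prounipotent. An element $\chi \in \fg$ with $\langle \chi, [\fk, \fk] \rangle = 0$ defines an additive character $\exp a \mapsto \langle \chi, a \rangle$ of $K$. Equivariance for $(K, \chi)$ refers to the pullback of the exponential D-module.

We use the following standard facts.
\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} The category $C^{K, \chi}$ is a full subcategory of $C$, and the right adjoint of the inclusion is an idempotent $e_{K, \chi} \in D(G)$. The functor $C \mapsto C^{K, \chi}$ is corepresented by $\Ind_K^G \chi = D(G)e_{K, \chi}$ and commutes with colimits and tensor products. Every $C$ is generated by its invariants for the congruence subgroups. A continuous right adjoint of an equivariant functor is equivariant.
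\item\label{R2} Let $B \subset A$ be such groups, with $B$ normal and $A/B$ a vector group, and let $\chi$ be a character of $A$. Let $Z$ be the affine space of characters of $A$ that agree with $\chi$ on $B$. By Fourier transform, $C^{B, \chi}$ is a module over $(D(Z), \otimes^!)$, with fiber $C^{A, z}$ at $z$.
\item\label{R3} A nonzero module over $(D(Z), \otimes^!)$ has a nonzero fiber at some geometric point. Indeed $D(Z)$ is generated by direct images from geometric points. Similarly, by Mellin transform, a nonzero $T$-category has nonzero $(T, s)$-invariants for some $s$ defined over an extension of $k$.
\item\label{R4} An object of $D(K, \chi \backslash G/K', \chi')$ has zero $!$-fiber at a geometric point $g$ unless the two characters agree on $K \cap gK'g^{-1}$. Equivalently, the fiber is zero unless $\chi + \fk^\perp$ meets $\Ad_g(\chi' + \fk'^\perp)$. A D-module whose fibers at all geometric points vanish is zero.
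\item\label{R5} Let $L$ be connected reductive with Borel subgroup $TU$. A nonzero $L$-category has nonzero $U$-invariants. The weakly $T \times T$-equivariant version of $D(U \backslash L/U)$ is rigid, and so is generated by dualizable objects. See \cite{BZGO20} for both statements.
\end{enumerate}

\subsection*{Heisenberg groups}
Let $B$ be compact open and prounipotent, and let $B^+$ be a normal subgroup such that $\oV = B/B^+$ is a vector group. Suppose that $\chi \in \fg$ defines a $B$-invariant character of $B^+$, and that the form $\langle \chi, [a, b] \rangle$ on $\oV$ is symplectic. For an isotropic subspace $A \subset \oV$, the element $\chi$ defines a character of the preimage $B_A \subset B$. Write $e_A$ for the corresponding idempotent.

\begin{lemma}\label{Stone}
Let $C$ be a $B$-category.
\begin{enumerate}[label=(\alph*)]
\item\label{Stone1} The functor $\Ind_{B_{A^\perp}}^B C^{B_A, \chi} \rightarrow C^{B^+, \chi}$ is an equivalence.
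\item\label{Stone2} If $A$ and $A'$ are Lagrangian, then $\End_B(\Ind_{B_A}^B \chi) \simeq \Vect$ and $e_Ae_{A'}e_A \sim e_A$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \ref{R2}, the category $C^{B^+, \chi}$ lives over the space of extensions of $\chi$ to $B_A$. Conjugation makes this space a torsor for $\oV/A^\perp$, which gives \ref{Stone1}.

By \ref{R4}, every object of $e_AD(B)e_A$ is supported on $B_A$, so this category is $\Vect$. In particular $e_Ae_{A'}e_A$ is the tensor product of $e_A$ with the $!$-fiber at the origin of the constant sheaf on $A'/(A \cap A')$. This gives \ref{Stone2}.
\end{proof}

\subsection*{Gradings}
A \emph{grading} $x$ is an $\bR$-grading of the $k[t^{\pm 1}]$-module $k[t^{\pm 1}]^n$, with $\deg t = 1$. It makes $\fg$ a completed graded Lie algebra, and the pairing is perfect between degrees $d$ and $-d$. For a graded subspace $\fa$, we write $\fa_{x, d}$, $\fa_{x, \geq d}$ and $\fa_{x, > d}$, omitting $x$ when it is fixed. Let $G_x$ and $G_{x, > d}$ be the subgroups with Lie algebras $\fg_{x, \geq 0}$ and $\fg_{x, > d}$.

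The Jordan components $\xi_s, \xi_n$ of a homogeneous element $\xi$ are homogeneous of the same degree. This follows by setting $t = 1$ and using the corresponding fact for $\bR/\bZ$-gradings of $\mathfrak{gl}_n(k)$.

\begin{lemma}\label{Hensel}
Let $\fh \subset \fg$ be the centralizer of some commuting homogeneous semisimple elements, and let $\xi \in \fh_{-r}$. Write $\fh = \fh' \oplus U$, where $\fh'$ is the centralizer of $\xi_s$ and $U = [\xi_s, \fh]$. Let $\fa \subset U_{>0}$ be a graded lattice with $U_{>c} \subset \fa \subset U_{\geq c}$ for some $c \geq 0$. Then the map
\[\fa \times (\xi + \fh'_{>-r}) \rightarrow \xi + \fh'_{>-r} + [\xi, \fa], \qquad (a, \eta) \mapsto \Ad_{\exp a} \eta\]
is an isomorphism. It remains so after truncating $\fa$ at any degree $d$ and the other spaces at degree $d - r$.
\end{lemma}
\begin{proof}
In degree $d - r$, the output equals $\eta + [a, \xi]$ plus a polynomial in the components of $a$ and $\eta$ of degrees less than $d$ and $d - r$ respectively. Since $\ad \xi$ is bijective on $U$, we can solve uniquely for one degree at a time.
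\end{proof}

\section{Types}\label{SecTypes}
In this section we construct the pair $(K, \ph)$ and determine the support of its Hecke category. We then study how the pair changes as a point moves in the apartment of $M$.

\subsection*{The subgroups}
Fix an irregular type and write $F^n = \bigoplus \bE_i$, where $\bE_i = E_i^{m_i}$. Let $v_1, \dots, v_m$ be the standard basis over the fields $E_i$. A point $x$ of the \emph{apartment} $\bA \coloneqq \bR^m$ defines a grading by $\deg u_a^jv_a = x_a + j/e_a$. Let $W \subset M$ be the extended affine Weyl group, realized as the monomial matrices whose nonzero entries are powers of the $u_i$. It acts on $\bA$.

We regard $\ph$ as the element of $\fg$ that acts on $\bE_i$ by $\ph_i$. Its centralizer is $\fm \coloneqq \operatorname{Lie} M$. The homogeneous components of $\ph = \sum_{r > 0} \ph_{-r}$ do not depend on $x$, and they are semisimple and central in $\fm$.

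\begin{remark}\label{Converse}
Conversely, fix a grading and finitely many commuting semisimple elements $\ph_{-r}$ of degrees $-r < 0$. They generate a reduced commutative graded algebra, which is finite over $k[t^{\pm 1}]$ and hence is a product of rings $k[u_i^{\pm 1}]$. Graded modules over these rings are free. So after a choice of homogeneous basis, $\sum \ph_{-r}$ is an irregular type and the grading lies in its apartment.
\end{remark}

Let $\fg^{\leq r}$ be the centralizer of the components of $\ph$ of degree $< -r$. Let $\fg^{<r}$ be the centralizer of those of degree $\leq -r$. Put $V^r \coloneqq [\ph_{-r}, \fg^{\leq r}]$. There are orthogonal, graded, $M$-stable decompositions
\[\fg^{\leq r} = \fg^{<r} \oplus V^r, \qquad \fg = \fm \oplus V, \qquad V \coloneqq \textstyle\bigoplus_r V^r.\]
We have $[\fg^{<r}, V^r] \subset V^r$ and $[V^r, V^r] \subset \fg^{\leq r}$. The form $\langle \ph_{-r}, [a, b] \rangle$ on $V^r$ is a perfect pairing between degrees $d$ and $r - d$. Define
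\[V_x^> \coloneqq \bigoplus_r V^r_{x, >r/2}, \qquad \oV_x \coloneqq \bigoplus_r V^r_{x, r/2},\]
and
\[J_x^+ \coloneqq \exp(\fm_{x, >0} \oplus V_x^>), \qquad J_x \coloneqq \exp(\fm_{x, >0} \oplus V_x^> \oplus \oV_x).\]
The bracket relations show that these are groups. They also show that $\ph$ is a $J_x$-invariant character of $J_x^+$, which induces on $J_x/J_x^+ = \oV_x$ the symplectic form above. Thus Lemma \ref{Stone} applies.

Let $M_x = L_x \ltimes M_{x, >0}$ be the parahoric subgroup of $M$ at $x$, where $\operatorname{Lie} L_x = \fm_{x, 0}$. The group $L_x$ is a product of general linear groups. Its blocks are the classes of the $x_a$ modulo $\frac{1}{e_i}\bZ$ within each factor of $M$. Put
\[Q_x \coloneqq M_xJ_x = L_x \ltimes J_x.\]

\subsection*{Lagrangians}
The extension $E_i/F$ is cyclic. Choose a generator $\sigma_i$ of its Galois group, acting coordinatewise on $\bE_i$. Then
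\[V = \bigoplus_{i \neq i'} \Hom_F(\bE_i, \bE_{i'}) \oplus \bigoplus_i \bigoplus_{0 < j < e_i} \mathfrak{gl}_{m_i}(E_i)\sigma_i^j.\]
Let $V^{\mathrm{pos}}$ be the sum of the terms with $i < i'$ or $j < e_i/2$. Let $V^{\mathrm{sym}}$ be the sum of the terms with $j = e_i/2$, and let $V^{\mathrm{neg}}$ be the sum of the others. These are graded and $M$-stable. The subspaces $\oV_x^{\mathrm{pos}}$ and $\oV_x^{\mathrm{neg}}$ of $\oV_x$ are isotropic, dual to each other, and orthogonal to $\oV_x^{\mathrm{sym}}$.

\begin{lemma}\label{Lagrangian}
The center of $L_x$ has no nonzero invariants in $\oV_x^{\mathrm{sym}}$. Hence $\oV_x$ contains an $L_x$-stable Lagrangian.
\end{lemma}
\begin{proof}
For $e_i$ even, the term $\mathfrak{gl}_{m_i}(E_i)\sigma_i^{e_i/2}$ lies in a single $V^r$. A diagonal entry of this term is paired with itself, and it has dimension one in each degree in $\frac{1}{e_i}\bZ$. A line has no symplectic form, so $r/2 \notin \frac{1}{e_i}\bZ$. Therefore the entry $(a, b)$ can have a piece of degree $r/2$ only when $a$ and $b$ lie in different blocks of $L_x$.

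For the Lagrangian, take the sum of $\oV_x^{\mathrm{pos}}$ and the positive part of $\oV_x^{\mathrm{sym}}$ for a generic central cocharacter of $L_x$.
\end{proof}

A \emph{wall} is a hyperplane in $\bA$ on which a homogeneous vector of nonzero $T$-weight has degree $0$, or lies in some $V^r$ and has degree $r/2$. The walls cut $\bA$ into \emph{cells}, and the groups above depend only on the cell of $x$. The word \emph{alcove} always refers to the coarser decomposition by the affine root hyperplanes of $M$.

Call $y$ \emph{generic} if it lies on no wall. Then $L_y = T$, the group $G_y$ is an Iwahori subgroup of $G$, and $\oV_y$ consists of $T$-invariant vectors. By Lemma \ref{Lagrangian}, the subspace $\oV_y^{\mathrm{pos}}$ is Lagrangian. Define
\[K_y \coloneqq \exp(\fm_{y, >0} \oplus V_y^> \oplus \oV_y^{\mathrm{pos}}), \qquad e_y \coloneqq e_{K_y, \ph}.\]
Note that $wK_yw^{-1} = K_{wy}$ for $w \in W$.

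Fix a generic $y$, and set $K \coloneqq K_y$ and $I \coloneqq M_y$. Then $\cP_\ph = D(G)e_y$ and $\cH_\ph = e_yD(G)e_y$.

\subsection*{Intertwining}
The next proposition shows that different irregular types do not interact, and that $\cH_\ph$ has the same strata as $\cH_M$.

\begin{proposition}\label{Intertwining}
If $\ph \neq \ph'$, then $(\cP_{\ph'})^{K, \ph} \simeq 0$. The fibers of an object of $\cH_\ph$ vanish outside
\[KMK = \textstyle\bigsqcup_{w \in W} KTwK.\]
\end{proposition}
\begin{proof}
Since $\fk \cap V^r$ is a Lagrangian lattice in $V^r$, we have
\[\fk^\perp = \fm_{\geq 0} \oplus \textstyle\bigoplus_r [\ph_{-r}, \fk \cap V^r].\]
The coset $\ph + \fk^\perp$ is stable under $K$. Suppose that an element $\eta$ of this coset lies in $\fg^{\leq r}$. Subtract the components of $\ph$ of degree $< -r$, which are central in $\fg^{\leq r}$. Then apply Lemma \ref{Hensel} with $\xi = \ph_{-r}$ and $\fa = \fk \cap V^r$. This conjugates $\eta$ into $\fg^{<r}$ by an element of $K$. By induction, every element of $\ph + \fk^\perp$ is $K$-conjugate to an element of $\ph + \fm_{\geq 0}$.

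Elements of $\fm_{\geq 0}$ commute with $\ph$ and have integral eigenvalues. Therefore $\ph$ can be recovered from any $\eta \in \ph + \fm_{\geq 0}$. It acts on each generalized eigenspace of $\eta$ by the polar part of the eigenvalue.

So if $\ph + \fk^\perp$ meets $\Ad_g(\ph' + \fk'^\perp)$, then some element of $KgK'$ conjugates $\ph'$ to $\ph$. Both claims now follow from \ref{R4} and the Bruhat decomposition of $M$, because $I^0 \subset K$.
\end{proof}

The sets $KTwK$ are closed in the Bruhat cells $G_ywG_y$, and these cells are pairwise distinct. Let $\cH_\ph^w \subset \cH_\ph$ be the full subcategory of objects that are $*$-extended from $G_ywG_y$. By Proposition \ref{Intertwining} it is generated by $D(T)\nabla_w$, where
\[\nabla_w \coloneqq e_y\delta_we_y.\]
The Cousin filtration shows that the $\cH_\ph^w$ together generate $\cH_\ph$. The subcategory $\cH_\ph^1$ is monoidally equivalent to $D(T)$. Its inclusion has a continuous right adjoint $i^!$, which kills $\cH_\ph^w$ for $w \neq 1$. The same notation and statements apply to $\cH_M$.

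\subsection*{Wall crossing}
We now compare the idempotents at different generic points.

\begin{proposition}\label{Crossing}
Let $z, z', z''$ be generic.
\begin{enumerate}[label=(\alph*)]
\item\label{Crossing1} If $z'$ lies on the segment from $z$ to $z''$, then $e_ze_{z'}e_{z''} \simeq e_ze_{z''}$.
\item\label{Crossing2} If $z'$ lies in the same alcove as $z$ or as $z''$, then $e_ze_{z'}e_{z''} \sim e_ze_{z''}$. In particular $e_ze_{z'}$ is an equivalence $C^{K_{z'}, \ph} \rightarrow C^{K_z, \ph}$ when $z$ and $z'$ lie in the same alcove.
\item\label{Crossing3} If $w, v \in W$ satisfy $\ell(wv) = \ell(w) + \ell(v)$, then $\nabla_w\nabla_v \sim \nabla_{wv}$.
\end{enumerate}
\end{proposition}
\begin{proof}
The $T$-invariant part of $\fk_z$ does not depend on $z$. Any other homogeneous weight vector in $\fm$ or $V^r$ belongs to $\fk_z$ exactly when a certain affine function of $z$ is positive. So in \ref{Crossing1} we have
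\begin{equation}\label{Convex}
\fk_{z'} = (\fk_{z'} \cap \fk_z) + (\fk_{z'} \cap \fk_{z''}).
\end{equation}
Then $K_{z'}$ is the product of the two corresponding subgroups, and $e_{z'}$ is the product of their idempotents. These are absorbed by $e_z$ and $e_{z''}$ respectively. This proves \ref{Crossing1}.

For \ref{Crossing2}, by symmetry we may assume that $z$ and $z'$ lie in the same alcove. Suppose first that their cells are adjacent, and let $x$ be a general point of their common face. Then $K_z$ and $K_{z'}$ are the preimages in $J_x$ of two Lagrangians in $\oV_x$. So $e_ze_{z'}e_z \sim e_z$ by Lemma \ref{Stone}.

If $z''$ lies on the same side of the wall as $z'$, then \eqref{Convex} holds and we are done. Otherwise \eqref{Convex} holds with $z$ and $z'$ exchanged, and
\[e_ze_{z'}e_{z''} \simeq e_ze_{z'}e_ze_{z''} \sim e_ze_{z''}.\]
The general case follows by induction along a gallery. Indeed, if the claim holds for the pairs $(z, z_1)$ and $(z_1, z')$, then
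\[e_ze_{z'}e_{z''} \sim e_ze_{z_1}e_{z'}e_{z''} \sim e_ze_{z_1}e_{z''} \sim e_ze_{z''}.\]

For \ref{Crossing3} we must show that $e_ye_{wy}e_{wvy} \sim e_ye_{wvy}$. If $\ell(v) = 0$, this is \ref{Crossing2}. It remains to treat a simple reflection $v$. The alcoves of $wy$ and $wvy$ share a face, and $y$ lies on the same side of that face as $wy$. A general line from $y$ through the face contains generic points $z_1, z_2$ of these two alcoves, with $z_1$ between $y$ and $z_2$. By \ref{Crossing2} and \ref{Crossing1},
\[e_ye_{wy}e_{wvy} \sim e_ye_{z_1}e_{z_2}e_{wvy} \simeq e_ye_{z_2}e_{wvy} \sim e_ye_{wvy}. \qedhere\]
\end{proof}

In particular, up to equivalence $\cP_\ph$ does not depend on the choice of $y$.

\section{Weil categories}
In this section we construct an action on $\cP_\ph$ of each finite Hecke category of $M$.

Let $x$ lie in the closure of the alcove of $y$. Put
\[\cH_x \coloneqq D(I^0 \backslash M_x/I^0) \subset \cH_M.\]
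We have $M_x/I^0 = L_x/U$, where $U \subset L_x$ is a maximal unipotent subgroup. The group $Q_x$ acts on this variety through $L_x$.

Let $\oL \subset \oV_x$ be an $L_x$-stable Lagrangian, with preimage $\Lambda \subset J_x$. Extend $\ph$ to $M_x\Lambda = L_x \ltimes \Lambda$ trivially on $L_x$.

\begin{definition}
A \emph{Weil category} at $x$ is a $Q_x$-category that is equivalent to $\Ind_{M_x\Lambda}^{Q_x} \ph$ for some such $\Lambda$.
\end{definition}

Write $x' \geq x$ if $x$ lies in the closure of the cell of $x'$. In that case $Q_{x'} \subset Q_x$ and $J_{x'}^+ \supset J_x^+$.

\begin{proposition}\label{Weil}
Let $\cS$ be a Weil category at $x$, and let $x' \geq x$ lie in the closed alcove.
\begin{enumerate}[label=(\alph*)]
\item\label{Weil1} All Weil categories at $x$ are equivalent. The functor $\cS \otimes -$ from $L_x$-categories to $Q_x$-categories is fully faithful. The group of autoequivalences of $\cS$ is $\Pic(\Vect)$.
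\item\label{Weil2} The full subcategory $\cS' \coloneqq \cS^{J_{x'}^+, \ph}$ is a Weil category at $x'$.
\item\label{Weil3} The inclusions induce an equivalence
\[\Ind_{Q_{x'}}^{Q_x}(\cS' \otimes D(M_{x'}/I^0)) \rightarrow \cS \otimes D(M_x/I^0).\]
If $x'$ is generic, then the source is $\Ind_{K_{x'}}^{Q_x} \ph$.
\end{enumerate}
\end{proposition}
\begin{proof}
The category $\Ind_{M_x\Lambda}^{Q_x} \ph$ corepresents $C \mapsto (C^{\Lambda, \ph})^{L_x}$. By Lemma \ref{Stone}\ref{Stone2}, averaging gives an $L_x$-equivariant equivalence between the invariants for any two choices of $\Lambda$. So all Weil categories are equivalent.

The same lemma gives $\End_{J_x}(\cS) \simeq \Vect$. Hence $\Hom_{J_x}(\cS, \cS \otimes \cN) \simeq \cN$ for any $L_x$-category $\cN$, which is the fully faithfulness. In particular $\End_{Q_x}(\cS) \simeq D(\mathrm{pt}/L_x)$. Since $L_x$ is connected, the invertible objects of this category form $\Pic(\Vect)$. This proves \ref{Weil1}.

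For \ref{Weil2}, decompose $\oV_x = \oV^{<0} \oplus \oV^0 \oplus \oV^{>0}$ according to the sign of the $T$-weight on $x' - x$. The Lagrangian $\oL$ decomposes in the same way. We have $\oV_{x'} = \oV^0$, and $J' \coloneqq J_x \cap J_{x'}^+$ is the preimage in $J_x$ of $\oV^{>0}$.

Objects of $\cS$ are twisted D-modules on $Q_x/M_x\Lambda = \oV_x/\oL$. The subgroup $\oV^{>0} \cap \oL$ acts trivially on this space. So every $(J', \ph)$-equivariant object is supported on
\[(\oV^{>0} \cap \oL)^\perp/\oL = (\oV^{\geq 0} + \oL)/\oL.\]
This is the $Q_{x'}$-orbit of the base point. It is closed, and the stabilizer is $H \coloneqq M_{x'}(\Lambda \cap J_{x'})$.

The subgroups $J'$ and $J_{x'}^+$ are normal in $Q_{x'}$. Moreover $HJ' = HJ_{x'}^+ = M_{x'}\Lambda'$, where $\Lambda' \subset J_{x'}$ is the preimage of the Lagrangian $\oL \cap \oV^0$. Therefore
\begin{equation}\label{SameInvariants}
\cS^{J', \ph} = \cS^{J_{x'}^+, \ph} \simeq \Ind_{M_{x'}\Lambda'}^{Q_{x'}} \ph,
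\end{equation}
which proves \ref{Weil2}.

For \ref{Weil3}, choose a generic $x'' \geq x'$ in the alcove. By the two out of three property it suffices to treat the pairs $x'' \geq x'$ and $x'' \geq x$. So we may assume that $x'$ is generic. Then $M_{x'}/I^0 = T$, and we induce in two stages through $IJ_x$.

Since $IJ_x/Q_{x'} = \oV_x/\oV^{\geq 0}$, the first stage gives $\cS \otimes D(T)$, by \eqref{SameInvariants} and Lemma \ref{Stone}\ref{Stone1}. The group $IJ_x$ is the preimage of the Borel subgroup $TU \subset L_x$. So the second stage gives $\cS \otimes D(L_x/U)$, by the projection formula. Finally $\cS' \simeq \Ind_{TK_{x'}}^{Q_{x'}} \ph$, and therefore $\cS' \otimes D(T) \simeq \Ind_{K_{x'}}^{Q_{x'}} \ph$.
\end{proof}

\section{Construction of the functor}
In this section we construct a monoidal functor $\cH_M \rightarrow \cH_\ph$ that is compatible with the strata, in the following sense.

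\begin{definition}
A monoidal functor $\Phi: \cH_M \rightarrow \cH_\ph$ is \emph{stratified} if
\begin{enumerate}[label=(\roman*)]
\item it restricts to the identity of $D(T)$ on the strata with $w = 1$,
\item for every $w \in W$, it maps $\cH_M^w$ into $\cH_\ph^w$, and the image generates $\cH_\ph^w$.
\end{enumerate}
\end{definition}

\subsection*{The isotypic case}
Assume here that $M = \GL_m(E)$ has a single factor. The closed alcove, modulo simultaneous translation of all coordinates, is a simplex. Let $\Sigma$ be the poset of cells of this simplex, with an arrow $x' \rightarrow x$ whenever $x' \geq x$. It is contractible.

The stabilizer in $W$ of the alcove is an infinite cyclic group $\Omega$, with generator $\varpi$. Let $\Sigma/\Omega$ be the homotopy quotient category. Its classifying space is a circle.

\begin{proposition}\label{Isotypic}
If $M$ has a single factor, then there is a stratified monoidal functor $\Phi: \cH_M \rightarrow \cH_\ph$.
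\end{proposition}
\begin{proof}
For $x \in \Sigma$, let $\mathfrak{S}_x$ be the space of Weil categories at $x$. For $x' \geq x$, passing to the full subcategory of Proposition \ref{Weil}\ref{Weil2} gives a map $\mathfrak{S}_x \rightarrow \mathfrak{S}_{x'}$. These maps compose because the subgroups $J_x^+$ are nested, and they commute with conjugation by $\varpi$. So they define a diagram of spaces over $\Sigma/\Omega$.

By Proposition \ref{Weil}\ref{Weil1}, each $\mathfrak{S}_x$ is a classifying space of $\Pic(\Vect)$. The transition maps commute with tensoring by $\Pic(\Vect)$, so they are equivalences. The diagram is therefore a fibration over a circle with connected fibers, and it has a section.

Fix a section. It consists of Weil categories $\cS_x$ and $Q_{x'}$-equivariant inclusions $\cS_{x'} \rightarrow \cS_x$, coherently and $\Omega$-equivariantly. Define
\[\cP_x \coloneqq \Ind_{Q_x}^G(\cS_x \otimes D(M_x/I^0)).\]
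This has commuting actions of $G$ on the left and $\cH_x$ on the right. For $x' \geq x$ the functor $\cP_{x'} \rightarrow \cP_x$ is linear over $G$ and $\cH_{x'}$. By Proposition \ref{Weil}\ref{Weil3} it is an equivalence, and $\cP_y \simeq \cP_\ph$. Lemma \ref{Colimit} below now gives a right action of $\cH_M$ on $\cP_\ph$ that commutes with $G$. This is the same as a monoidal functor $\Phi: \cH_M \rightarrow \cH_\ph$. By construction it is the identity on $D(T)$.

It remains to check the other strata. We have $\fg = \bigoplus_j \fm\sigma^j$ with $\sigma$ of degree zero. So $G_x = G_y$ for every $x$ in the open alcove. The equivalences between the $\cP_x$ for such $x$ are therefore induced from $G_y$. Hence they preserve the subcategories $\cH_\ph^w$, and we are free to move $y$ inside the alcove.

The object $\Phi(\nabla_\varpi)$ is the composite of translation by $\varpi$ with equivalences induced from $G_y$. So it is invertible and supported on $G_y\varpi$. It follows that $\Phi$ identifies $\cH_M^w$ with $\cH_\ph^w$ for all $w \in \Omega$.

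Now let $s$ be a simple reflection. Choose a general point $x$ on the corresponding face of the alcove, and take $y \geq x$. By Proposition \ref{Weil}\ref{Weil1} and \ref{Weil3},
\[\cH_x \simeq \End_{L_x}(D(L_x/U)) \simeq \End_{Q_x}(\Ind_K^{Q_x} \ph).\]
So $\Phi$ identifies $\cH_x$ with the subcategory of $\cH_\ph$ supported on $Q_x$. By Proposition \ref{Intertwining}, the strata of this subcategory are $TK$ and $KTsK$. Thus $\cH_\ph^s$ is the right orthogonal of $\cH_\ph^1$ in it, just as $\cH_M^s$ is the right orthogonal of $\cH_M^1$ in $\cH_x$. Therefore $\Phi$ identifies $\cH_M^s$ with $\cH_\ph^s$.

For general $w$, choose a reduced expression. By Proposition \ref{Crossing}\ref{Crossing3}, the products of objects from the strata of its factors lie in $\cH_\ph^w$ and generate it. The same is true in $\cH_M$. So $\Phi$ is stratified.
\end{proof}

The proof relied on the following variant of the colimit theorem of \cite{TT20}. We include an argument, since we need the statement for all D-modules. Being an equivalence linear over DG categories, it also applies to modules with a commuting $G$-action.

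\begin{lemma}\label{Colimit}
Restriction is an equivalence $\cH_M\module \rightarrow \lim_{x \in \Sigma/\Omega} \cH_x\module$. The same holds for right modules.
\end{lemma}
\begin{proof}
Let $\cH^\circ \subset \cH_M$ be the part supported on the neutral component, and let $W^\circ \subset W$ be the Coxeter subgroup. Since $\cH_M = \cH^\circ \rtimes \Omega$, it suffices to prove the statement for $\cH^\circ$ and $\Sigma$.

Restriction is conservative, and its left adjoint is $(\cN_x) \mapsto \colim_x \cH^\circ \otimes_{\cH_x} \cN_x$. As $\Sigma$ is contractible, the $\cN_x$ have a common underlying $T$-category $\cN$. We must show that the map from $\cN$ to the colimit is an equivalence.

For a Bruhat closed subset $S \subset W^\circ$, let $\cH(S)$ be the category of objects supported on $ISI$. Let $W_x$ be the Weyl group of $L_x$, and put
\[\mathscr{F}(S) \coloneqq \colim_x \cH(SW_x) \otimes_{\cH_x} \cN_x.\]
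Then $\mathscr{F}(\{1\}) \simeq \cN$. Enumerate $W^\circ$ in order of length, and let $S \subset S' = S \cup \{w\}$ be consecutive nonempty initial segments. It suffices to show that $\mathscr{F}(S) \simeq \mathscr{F}(S')$.

Let $\Sigma_w \subset \Sigma$ consist of the cells fixed by some simple reflection $s$ with $ws < w$. This is a union of some, but not all, of the facets of a simplex, so it is contractible. Put $A_x \coloneqq \cH(S')$ for $x \in \Sigma_w$, and $A_x \coloneqq \cH(S)$ otherwise. We claim that $\cH(S'W_x) \otimes_{\cH_x} \cN_x$ is the pushout of
\begin{equation}\label{Pushout}
\cH(S') \otimes_{D(T)} \cN \leftarrow A_x \otimes_{D(T)} \cN \rightarrow \cH(SW_x) \otimes_{\cH_x} \cN_x.
\end{equation}
If $x \in \Sigma_w$, this holds because $S'W_x = SW_x$. Otherwise $w$ is minimal in $wW_x$. Then the convolution map $IS'I \times^I M_x \rightarrow IS'M_x$ is proper and is an isomorphism over the complement of $ISM_x$. By proper descent for D-modules \cite{GR14}, the category $\cH(S'W_x)$ is the pushout of
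\[\cH(S') \otimes_{D(T)} \cH_x \leftarrow \cH(S) \otimes_{D(T)} \cH_x \rightarrow \cH(SW_x).\]
Tensoring with $\cN_x$ proves the claim.

The diagram \eqref{Pushout} is functorial in $x$. Since both $\Sigma$ and $\Sigma_w$ are contractible, $\colim_x A_x \simeq \cH(S')$. So the left arrow becomes an equivalence after taking the colimit over $x$, and $\mathscr{F}(S) \simeq \mathscr{F}(S')$.
\end{proof}

\subsection*{The Jacquet functor}
We now allow several factors.

\begin{proposition}\label{General}
For every irregular type there is a stratified monoidal functor $\cH_M \rightarrow \cH_\ph$.
\end{proposition}
\begin{proof}
Let $\bL \coloneqq \prod \GL_F(\bE_i)$, a Levi subgroup of $G$ containing $M$. The group $K^\bL \coloneqq K \cap \bL$ is the product of the groups attached to the factors of $\ph$. Let $e^\bL$ be its idempotent and $\cH_\ph^\bL$ its Hecke category in $\bL$. Proposition \ref{Isotypic} gives a stratified functor $\cH_M \rightarrow \cH_\ph^\bL$. So it suffices to construct a monoidal functor $\Psi: \cH_\ph^\bL \rightarrow \cH_\ph$ which is the identity on $D(T)$ and satisfies $\Psi(e^\bL\delta_we^\bL) \sim \nabla_w$.

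Choose $\nu \in \bA$ that is constant on each factor, with distinct values on distinct factors. Let $N, N^- \subset G$ be the unipotent radicals on whose weights $\nu$ is positive and negative. Let $c$ run through an increasing unbounded sequence, starting at $0$, for which the points $y + c\nu$ are generic. These points all lie in one alcove. Write $K_c$ and $e_c$ for their groups and idempotents. Then
\[K_c = N_cK^\bL N_c^-,\]
where the $N_c$ increase to $N$ and the $N_c^-$ decrease to the trivial group. The character $\ph$ is trivial on $N_c$ and $N_c^-$.

Consider the Jacquet category $C_N = \colim_c C^{N_c}$ and the $\bL$-equivariant projection $p: C \rightarrow C_N$. For $c \leq c'$ we have $K_c \cap K_{c'} = N_cK^\bL N_{c'}^-$. By \ref{R1},
\[(C_N)^{K^\bL, \ph} \simeq \colim_{c \leq c'} C^{K_c \cap K_{c'}, \ph} \simeq \colim_c C^{K_c, \ph},\]
where the second equivalence holds because the diagonal is cofinal. The transition functors in the last colimit are $e_{c'}e_c$, and they are equivalences by Proposition \ref{Crossing}\ref{Crossing2}. So $p$ restricts to an equivalence
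\[C^{K, \ph} \simeq (C_N)^{K^\bL, \ph},\]
naturally in $C$. The action of $\cH_\ph^\bL$ on the right side defines $\Psi$, and $\Psi$ is the identity on $D(T)$.

Let $X \in C^{K, \ph}$ and $w \in W$. For large $c$, the object $\delta_wX$ is $N_c^-$-invariant. Since $p$ is unchanged by averaging over $N_c$, we get
\[e^\bL\delta_w\,p(X) \simeq p(e_c\delta_wX).\]
On the other hand, Proposition \ref{Crossing}\ref{Crossing2} gives
\[p(\nabla_wX) \simeq p(e_ce_ye_{wy}\delta_wX) \sim p(e_c\delta_wX).\]
These identifications are natural in $C$ and $X$, so $\Psi(e^\bL\delta_we^\bL) \sim \nabla_w$.
\end{proof}

\section{Fully faithfulness}
This section proves parts \ref{Structure1} and \ref{Structure2} of Theorem \ref{Structure}.

\subsection*{The Hecke categories}
Part \ref{Structure1} follows from Proposition \ref{General} and the next result.

\begin{proposition}\label{Recognition}
Every stratified monoidal functor $\Phi: \cH_M \rightarrow \cH_\ph$ is an equivalence.
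\end{proposition}
\begin{proof}
The image of $\Phi$ generates $\cH_\ph$, so it suffices to prove that $\Phi$ is fully faithful. The natural map $\Phi i^! \rightarrow i^!\Phi$ is an isomorphism. Indeed both sides are continuous, they agree on $\cH_M^1$, and they vanish on $\cH_M^w$ for $w \neq 1$.

Pass to weak $T \times T$-invariants on both sides, and denote the result by a tilde. Weak invariants define a Morita equivalence between $D(T)$ and Harish-Chandra bimodules for $T$. So $\widetilde{\Phi}$ is monoidal, and it suffices to prove that $\widetilde{\Phi}$ is fully faithful. The unit lies in the stratum $w = 1$. Hence for every $Y \in \widetilde{\cH}_M$,
\begin{equation}\label{Unit}
\Hom(1, Y) \simeq \Hom(1, i^!Y) \simeq \Hom(1, i^!\widetilde{\Phi}Y) \simeq \Hom(1, \widetilde{\Phi}Y).
\end{equation}
If $X$ is dualizable, then applying \eqref{Unit} to $X^\vee Y$ gives $\Hom(X, Y) \simeq \Hom(\widetilde{\Phi}X, \widetilde{\Phi}Y)$.

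Finally, $\widetilde{\cH}_M$ is generated by products of length zero elements and objects of the finite Hecke categories. By \ref{R5} it is therefore generated under colimits by dualizable objects.
\end{proof}

\subsection*{The blocks}
We next show that each irregular type cuts out a full subcategory of every representation.

\begin{proposition}\label{Block}
For $C \in G\module$, the functor $\kappa: \cP_\ph \otimes_{\cH_\ph} C^{K, \ph} \rightarrow C$ is fully faithful and has a continuous right adjoint.
\end{proposition}
\begin{proof}
Compute the source by the bar complex relative to $D(T)$. Its augmentation is
\[\cP_\ph \otimes_{D(T)} C^{K, \ph} = \Ind_{TK}^G C^{K, \ph} \rightarrow C,\]
which has a continuous right adjoint by Lemma \ref{Clifford} below. Each face map is obtained from this functor, for $C$ or for $\cP_\ph$, by taking invariants and tensoring. By \ref{R1} the face maps also have continuous right adjoints. The colimit is the limit along these right adjoints, so $\kappa$ has a continuous right adjoint $\kappa^R$.

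By \ref{R1}, the unit $\id \rightarrow \kappa^R\kappa$ is $G$-equivariant. It is an isomorphism on the $(K, \ph)$-invariants, where $\kappa$ is the identity. These invariants generate the source under $G$ and colimits. So $\kappa$ is fully faithful.
\end{proof}

This proves Theorem \ref{Structure}\ref{Structure2}. Indeed, the functor there has right adjoint $C \mapsto (C^{K, \ph})_\ph$, and the unit is an equivalence by \ref{R1} and Proposition \ref{Intertwining}. Proposition \ref{Intertwining} also shows that $\kappa^R$ kills the subcategories attached to the other irregular types. So the direct sum of all these subcategories embeds in $C$, with a continuous right adjoint.

It remains to prove the lemma used above.

\begin{lemma}\label{Clifford}
The functor $\Ind_{TK}^G C^{K, \ph} \rightarrow C$ has a continuous right adjoint.
\end{lemma}
\begin{proof}
For $r > 0$, let $Q^{\leq r}$ be the subgroup of $G_y$ generated by $J_y$ and the connected subgroup with Lie algebra $\fg^{\leq r}_{\geq 0}$. Define $Q^{<r}$ in the same way. These groups form a finite chain from $Q_y$ to $G_y$.

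We claim that for each group $Q$ in the chain, $\Ind_{TK}^Q C^{K, \ph} \rightarrow C$ is fully faithful and has a continuous right adjoint. The case $Q = G_y$ implies the lemma, because $G/G_y$ is ind-proper. For $Q = Q_y = TJ_y$ the source is $C^{J_y^+, \ph}$, by Lemma \ref{Stone}\ref{Stone1}.

We now pass from $Q^{<r}$ to $Q^{\leq r}$. Consider the normal subgroups
\[A \coloneqq \exp\Big(\fg^{\leq r}_{>r/2} \oplus \bigoplus_{r' > r} V^{r'}_{>r'/2}\Big), \qquad B \coloneqq \exp\Big(\fg^{\leq r}_{>r} \oplus \bigoplus_{r' > r} V^{r'}_{>r'/2}\Big)\]
of $Q^{\leq r}$. They are contained in $J_y^+$, and $Q^{\leq r}$ fixes the character $\ph$ of $B$. Subtracting the components of $\ph$ of degree $< -r$ identifies the space of \ref{R2} with
\[Z = \fg^{\leq r}_{\geq -r}/\fg^{\leq r}_{\geq -r/2}.\]
The subgroup of $Q^{\leq r}$ with Lie algebra $\fg^{\leq r}_{\geq 0}$ acts on $Z$ by conjugation, and $\exp V^{r'}_{\geq r'/2}$ acts trivially for $r' \geq r$.

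Let $Y \subset Z$ be the image of $\ph_{-r} + \fg^{<r}_{>-r}$. It is stable under $Q^{<r}$ and contains the character $\ph$ of $A$. So the subcategory $\Ind_{TK}^{Q^{<r}} C^{K, \ph}$ lies in the part $C_Y \subset C^{B, \ph}$ supported on $Y$.

By Lemma \ref{Hensel}, the map $Q^{\leq r} \times^{Q^{<r}} Y \rightarrow Z$ is an isomorphism onto the preimage of an orbit in $\fg^{\leq r}_{-r}$. This is the orbit of $\ph_{-r}$ under the torus with Lie algebra $\fg^{\leq r}_0$. On each $E_av_a$, the element $\ph_{-r}$ is either zero or an invertible monomial matrix. Its orbit under the diagonal torus of $G$ is therefore closed, since it is cut out by fixing the products along the cycles. The orbit under any subtorus is then closed too.

Thus $\Ind_{Q^{<r}}^{Q^{\leq r}} C_Y$ is the full subcategory of $C^{B, \ph}$ supported on a closed subset of $Z$. Its inclusion has a continuous right adjoint. Induction preserves full subcategories with continuous right adjoints, so the claim follows.
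\end{proof}

\section{Exhaustion}
This section proves Theorem \ref{Structure}\ref{Structure3}. We construct the irregular type one term at a time, starting with the most singular.

\subsection*{Partial types}
A \emph{partial type of level} $\rho \geq 0$ consists of an irregular type $\ph$, all of whose components have degree $< -\rho$, and a point $x$ of its apartment. We allow $\ph$ to be defined over an algebraically closed extension of $k$, and we extend the scalars of $C$ without further mention. Put
\[J_{x, \rho}^+ \coloneqq \exp(\fm_{x, >\rho} \oplus V_x^>) \subset J_x^+.\]
The partial type \emph{appears} in $C$ if $C^{J_{x, \rho}^+, \ph} \not\simeq 0$.

\begin{proposition}\label{Exhaustion}
Suppose that $C^{G_{x, >\rho}} \not\simeq 0$ for some grading $x$ and some $\rho \geq 0$. Then some $\tau(\ph, s)$ occurs in $C$, where all components of $\ph$ have degree $\geq -\rho$.
\end{proposition}

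By \ref{R1} the hypothesis holds for every nonzero $C$. So this proves Theorem \ref{Structure}\ref{Structure3}.

\begin{proof}
The partial type $(0, x)$ of level $\rho$ appears in $C$. Apply Lemmas \ref{Discrete} and \ref{Descent} below alternately. This gives a strictly decreasing sequence of nonnegative levels with bounded denominators. So a partial type $(\ph, x)$ of level zero appears, and the components of $\ph$ have degree $\geq -\rho$.

Thus $C^{J_x^+, \ph} \not\simeq 0$. Let $\Lambda \subset J_x$ be the preimage of an $L_x$-stable Lagrangian, and let $\cS$ be its Weil category. By Lemma \ref{Stone}\ref{Stone1}, the $L_x$-category $C^{\Lambda, \ph}$ is nonzero. Choose a generic $y \geq x$. By Proposition \ref{Weil}\ref{Weil3},
\[C^{K_y, \ph} \simeq \Hom_{Q_x}(\cS \otimes D(L_x/U), C) \simeq (C^{\Lambda, \ph})^U.\]
This is nonzero by \ref{R5}. Finally \ref{R3} provides $s$.
\end{proof}

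\subsection*{Lowering the level}
The first lemma used above ensures that the process terminates.

\begin{lemma}\label{Discrete}
There is an integer $d > 0$, depending only on $n$, with the following property. If $(\ph, x)$ appears at level $\rho$, then some $(\ph, x')$ appears at a level $\rho' \leq \rho$ with $d\rho' \in \bZ$.
\end{lemma}
\begin{proof}
Consider the pairs $(x', \rho')$ with $\rho' \geq 0$ and $J_{x', \rho'}^+ \subset J_{x, \rho}^+$. They form a closed polyhedron containing $(x, \rho)$. Its other defining inequalities have the form
\[x'_a - x'_b + c \leq \rho' \qquad \text{or} \qquad x'_a - x'_b + c \leq 0, \qquad c \in \tfrac{1}{2 \cdot n!}\bZ.\]
Choose a point of the polyhedron that minimizes $\rho'$. By Cramer's rule, the denominator of the minimum is bounded in terms of $n$. Invariants only grow when the group shrinks, so this partial type appears.
\end{proof}

The second lemma produces the next term of the irregular type.

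\begin{lemma}\label{Descent}
If $(\ph, x)$ appears at a level $\rho > 0$, then some $(\ph', x')$ appears at a smaller level, where $\ph' - \ph$ is homogeneous of degree $-\rho$ for $x$.
\end{lemma}
\begin{proof}
Let $A \coloneqq \exp(\fm_{x, >\rho/2} \oplus V_x^>)$. By \ref{R2} and \ref{R3}, there is an $\eta \in \fm_{x, \geq -\rho}$ with $C^{A, \ph + \eta} \not\simeq 0$. Let $\xi = \xi_s + \xi_n$ be the component of $\eta$ of degree $-\rho$.

By Remark \ref{Converse}, the element $\ph' \coloneqq \ph + \xi_s$ is an irregular type whose apartment contains $x$. We mark the objects attached to it with primes. Then
\[\fm = \fm' \oplus V'^\rho, \qquad V'^r = V^r \quad \text{for } r > \rho.\]
The group $M_{x, >0}$ normalizes $A$ and fixes $\ph$. So by Lemma \ref{Hensel} we may assume that $\eta \in \xi + \fm'_{x, >-\rho}$.

Consider the Lie algebras
\[\fb^+ \coloneqq \fm'_{x, \geq \rho} \oplus V_x'^{>} \subset \operatorname{Lie} A, \qquad \fb \coloneqq \fb^+ \oplus \oV'_x.\]
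On $\fb^+$, the character $\ph + \eta$ agrees with $\chi \coloneqq \ph' + \xi_n$. Hence $C^{\exp \fb^+, \chi} \not\simeq 0$. This character is invariant under $\exp \fb$. The form it induces on $\oV'_x$ is $\langle \ph_{-r}, [a, b] \rangle$ on the summands with $r > \rho$, and $\langle \xi, [a, b] \rangle$ on the summand with $r = \rho$. It is symplectic, because $\ad \xi$ is bijective on $V'^\rho$.

The kernels of the powers of $\xi_n \in \fm'$ are graded. So we may choose the homogeneous basis in Remark \ref{Converse} to make $\xi_n$ strictly triangular. Then there is a vector $\nu$ in the apartment of $\ph'$ on which all the weights of $\xi_n$ are at least $2$.

Let $P \subset \oV'_x$ be the sum of the weight spaces that are positive on $\nu$. The weights of $\chi$ are nonnegative on $\nu$, so $P$ is isotropic. Lemma \ref{Stone}\ref{Stone1} gives
\begin{equation}\label{Enlarged}
C^{\exp(\fb^+ \oplus P), \chi} \not\simeq 0.
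\end{equation}

Put $x' \coloneqq x + \epsilon\nu$ for small $\epsilon > 0$. Then
\[V_{x'}'^{>} = V_x'^{>} \oplus P, \qquad \fm'_{x', >\rho - \epsilon} \subset \fm'_{x, \geq \rho}.\]
So the group of $(\ph', x')$ at level $\rho - \epsilon$ is contained in the group in \eqref{Enlarged}. Since $\xi_n \in \fm'_{x', \geq -\rho + 2\epsilon}$, the character $\chi$ restricts to $\ph'$ on it. Therefore $(\ph', x')$ appears at level $\rho - \epsilon$.
\end{proof}

\section{Proof of the equivalence}\label{SecProof}
Theorem \ref{Structure} is now proved. In this section we describe both sides of Theorem \ref{Main} as products over the irregular types, and match the factors using the tame equivalence.

\subsection*{Restricted representations}
Let $D(T)^{\rest} \subset D(T)$ be the full subcategory generated by the Kummer character sheaves defined over $k$. Under Mellin transform it consists of the sheaves supported at closed points. The right adjoint to its inclusion is an idempotent $\varepsilon \in D(T)$. The fiber of $\varepsilon$ at $s$ is invertible if $s$ is defined over $k$, and is zero otherwise.

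An object of $\cH_M$ is fixed by $\varepsilon$ on the left if and only if it is fixed by $\varepsilon$ on the right, as one checks on each stratum. Such objects form a monoidal category $\cH_M^{\rest}$. Its modules are the $\cH_M$-modules on which $\varepsilon$ acts as the identity.

\begin{proposition}\label{Restricted}
The functor of Theorem \ref{Structure}\ref{Structure2} gives an equivalence
\[\textstyle\prod_\ph \cH_M^{\rest}\module \simeq G\module^{\rest}.\]
\end{proposition}
\begin{proof}
The functor is fully faithful by Theorem \ref{Structure}\ref{Structure1} and \ref{Structure2}. Let $C$ be in its image. Proposition \ref{Intertwining}, applied over $k'$, shows that the irregular type of any connection occurring in $C$ is defined over $k$. The description of the fibers of $\varepsilon$ shows the same for $s$. So $C$ has restricted variation.

Conversely, suppose that $C$ has restricted variation. Let $C' \subset C$ be the right orthogonal of the subcategory in Theorem \ref{Structure}\ref{Structure2}. Its inclusion has an equivariant left adjoint, so any connection occurring in $C'$ also occurs in $C$. Such a connection is therefore defined over $k$. But $(C')^{K, \ph} \simeq 0$ for every $\ph$ defined over $k$, and this persists after extension of scalars. So no connection occurs in $C'$, and $C' \simeq 0$ by Theorem \ref{Structure}\ref{Structure3}. Hence
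\[C \simeq \textstyle\bigoplus_\ph \cP_\ph \otimes_{\cH_\ph} C^{K, \ph}.\]

Now consider the kernel of $\varepsilon$ on $C^{K, \ph}$. Its $(T, s)$-invariants vanish for $s$ defined over $k$, by the definition of $\varepsilon$. They vanish for all other $s$ because $C$ has restricted variation. So the kernel is zero by \ref{R3}, and $C^{K, \ph}$ is a module over $\cH_M^{\rest}$.
\end{proof}

\subsection*{Restricted connections}
Now let $k = \bC$. The stack $\LS_n^{\rest}$ is obtained by applying the construction of \cite{AGKRRV20} to the Tannakian category of connections over $F$.

By the Levelt--Turrittin theorem (see \cite{Kat87}), this category is a direct sum indexed by the conjugacy classes of the pairs $(E_i, \ph_i)$. Each summand is equivalent to the category of regular singular connections over $E_i$, via
\[\cL \mapsto \Ind_{E_i}^F\Big(\cL \otimes \Big(d + \ph_i\frac{dt}{t} - \frac{e_i - 1}{2}\frac{du_i}{u_i}\Big)\Big).\]
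A regular singular connection is determined by its monodromy. Write $\sfM \coloneqq \prod \GL_{m_i}$ over $\bC$. We obtain
\[\LS_n^{\rest} \simeq \textstyle\bigsqcup_\ph (\sfM/\sfM)^{\rest},\]
where $(\sfM/\sfM)^{\rest}$ is the disjoint union of the formal completions of the adjoint quotient along the fibers of the characteristic polynomial.

Let $\St_\sfM^{\rest}$ be the pullback of the Steinberg stack of $\sfM$ to $(\sfM/\sfM)^{\rest}$. As explained in the introduction of \cite{DT25}, ind-coherent sheaves of categories with nilpotent singular support on the adjoint quotient are the modules over the convolution category of the Steinberg stack. Accordingly,
\begin{equation}\label{Spectral}
\TwoIndCoh_{\Nilp}(\LS_n^{\rest}) = \textstyle\prod_\ph \IndCoh(\St_\sfM^{\rest})\module,
\end{equation}
and the reader may take this as the definition.

\subsection*{Proof of Theorem \ref{Main}}
Using the uniformizers $u_i$, we regard $M$ as the loop group of the split group $\prod \GL_{m_i}$, whose dual group is $\sfM$.

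Theorem 1.1 of \cite{DT25} is a monoidal equivalence between the universal monodromic affine Hecke category of this group and ind-coherent sheaves on the Steinberg stack of $\sfM$. It is linear over the space of characteristic polynomials. Take complex coefficients and pass to the parts supported at closed points of this space, as in the introduction of \cite{DT25}. On the automorphic side we get the sheaves with locally finite monodromy. The Riemann--Hilbert correspondence identifies these with $\cH_M^{\rest}$. So there is a monoidal equivalence
\[\cH_M^{\rest} \simeq \IndCoh(\St_\sfM^{\rest}).\]
We normalize signs so that the Kummer sheaf with parameter $s$ corresponds to the monodromy of $\bigoplus_a (d + s_a\,du_a/u_a)$.

Combining this with Proposition \ref{Restricted} and \eqref{Spectral} gives
\[G\module^{\rest} \simeq \TwoIndCoh_{\Nilp}(\LS_n^{\rest}).\]
The summand of $C^{K, \ph}$ with generalized monodromy in the Weyl group orbit of $s$ corresponds to the component of $\tau(\ph, s)$. This proves the second assertion of the theorem. \qed

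\subsection*{Depth and central characters}
We finish with the two compatibilities mentioned in the introduction.

\begin{proposition}\label{Depth}
Let $C = \cP_\ph \otimes_{\cH_\ph} \cN$ be nonzero.
\begin{enumerate}[label=(\alph*)]
\item The least $\rho \geq 0$ such that $C^{G_{x, >\rho}} \not\simeq 0$ for some grading $x$ is the largest slope of $\tau(\ph, s)$.
\item The central subgroup $k[[t]]^\times$ acts on $(C^{K, \ph})^{T, s}$ through the character sheaf that corresponds to $\det \tau(\ph, s)$ under the residue pairing.
\end{enumerate}
\end{proposition}
\begin{proof}
The largest slope is the least $r \geq 0$ such that all components of $\ph$ have degree $\geq -r$. The group $G_{y, >r}$ lies in $K$, and $\ph$ is trivial on it. So $C^{G_{y, >r}} \not\simeq 0$. Conversely, suppose that $C^{G_{x, >\rho}} \not\simeq 0$. Proposition \ref{Exhaustion} gives a connection of slope at most $\rho$ that occurs in $C$. Its irregular type is $\ph$ by Proposition \ref{Intertwining}, so $r \leq \rho$.

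For the second statement, computing in the bases $1, u_a, \dots, u_a^{e_a - 1}$ in \eqref{Parameter} gives
\[\det \tau(\ph, s) \simeq d + \Big(\tr \ph + \sum_a s_a\Big)\frac{dt}{t}.\]
The restriction of $(s, \ph)$ from $TK$ to $k[[t]]^\times$ is given by pairing with the same 1-form.
\end{proof}

\end{document}
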